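# Striped Supersolid Ground States of the Hard Core Bose–Hubbard Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mean field theory and Monte Carlo simulations indicate that hard core bosons on the square lattice, with near and next near neighbor repulsion, form a striped supersolid when doped away from half filling. We prove that they do, in an open region of strong but finite couplings. In the thermodynamic limit every ground state has both spontaneous stripe order and a Bose condensate. The chemical potential is held fixed, and the coexistence is not a result of phase separation. We also determine the doping up to constant factors.

## I. Introduction

Whether the same bosons can form a crystal and a condensate at once is an old question [1]. Lattice models, which also describe quantum magnets and cold atoms, pose it in its simplest form. In this paper we study the hard core Bose–Hubbard Hamiltonian on a periodic $L\times L$ square lattice,

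$$H=-t\sum_{\langle xy\rangle}(a_x^\dagger a_y+a_y^\dagger a_x)+V_1\sum_{\langle xy\rangle}n_xn_y+V_2\sum_{\langle\langle xy\rangle\rangle}n_xn_y-\mu\sum_xn_x ,\tag{1}$$

with $n_x\in\{0,1\}$ and $t=1$. In spin language this is a spin-1/2 magnet in a field, with XY exchange and two competing Ising couplings.

Supersolids were first found in Eq. 1 within mean field theory [2]. Scalettar, Batrouni, Kampf and Zimanyi [3] reported checkerboard and striped supersolids in simulations of the doped model. Batrouni and Scalettar [4] later found that the checkerboard state phase separates and that the striped one is stable. Further simulations mapped out its extent [5].

We know of no proof that this phase exists. Reflection positivity gives condensation at half filling, including cases where a staggered field imposes a density modulation [6]. Quantum Pirogov–Sinai theory gives gapped solids [7]. A recent preprint of OpenAI [8] proves condensation without reflection positivity, for a dilute three dimensional gas with no crystal.

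To state our result, put $D=2V_2-V_1$ and let $\alpha>0$ solve $\alpha(D+1+\alpha)=1$. The doping, the stripe order parameter and the condensate density are

$$\delta=\frac12-\frac1{L^2}\sum_x\langle n_x\rangle,\qquad S=\frac1{L^4}\sum_{{\bf k}=(\pi,0),(0,\pi)}\Big\langle\Big|\sum_xe^{i{\bf k}\cdot x}n_x\Big|^2\Big\rangle,\qquad n_0=\frac1{L^4}\sum_{x,y}\langle a_x^\dagger a_y\rangle .$$

Perfect stripes have $S=1/4$.

*There are absolute constants $c,C,D_0>0$ and an integer $b$ with the following property. Suppose that*

$$D\ge D_0,\qquad V_1\ge D^3,\qquad \mu=2V_1+2+2\alpha-\varepsilon,\qquad D^{-5/4}\le\varepsilon\le D^{-9/8}.\tag{2}$$

*Then for all sufficiently large multiples $L$ of $b$, every ground state of Eq. 1 satisfies*

$$S\ge\frac15,\qquad c\,\varepsilon\sqrt D\ln D\le\delta\le C\varepsilon\sqrt D\ln D,\qquad n_0\ge\frac{\delta}{(\ln D)^{30}}.\tag{3}$$

Particle–hole symmetry gives the same result above half filling.

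Section II classifies the defects of the striped solid. Section III proves diagonal order. Section IV shows that the vacancies form a dilute gas and computes $\delta$. Section V proves that they condense. Related issues and conclusions follow in Sections VI and VII.

Distances are measured in the maximum norm. Constants $c,C$ may change from line to line but never depend on $D,V_1,\varepsilon$ or $L$. We take $D$ large after all constants have been chosen, and $L$ large after that.

## II. Strong Coupling Analysis

**Plaquettes and defects**

Up to a constant, the diagonal part of Eq. 1 is a sum $U=\sum_pu_p$ over plaquettes, with

$$u_p=\frac{V_1}4(n_p-1)(n_p-2)+\frac D2d_p+\frac\lambda4(2-n_p),\qquad\lambda=2+2\alpha-\varepsilon>2 .\tag{4}$$

Here $n_p$ counts the bosons on $p$, and $d_p$ counts its occupied diagonals. We distinguish three kinds of plaquette.

- A *plain* plaquette holds exactly two bosons, which are adjacent. It has $u_p=0$.
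- A *single* plaquette holds one boson and has $u_p=\lambda/4$.
- All others are *heavy* and have $u_p\ge D/2$. Those with $n_p=0,3,4$ are also called *extreme*, and have $u_p\ge V_1/2$.

A plain plaquette determines its plain neighbors, so only the four stripe patterns are plain everywhere.

A hop involves the six plaquettes touching its bond. We call it a *slide* if none of them is heavy before or after. The four sites flanking the bond must then be empty. The two plaquettes entered must end plain, and the two left must begin plain. A slide is therefore the move $1011\leftrightarrow1101$ along a row or column, with the eight flanking sites empty.

The two plaquettes containing the bond are single, and we say that the slide *serves* them. No plaquette is served twice, since the two directions open to its boson put contradictory conditions on that boson's neighbors. A plaquette is *faulty* if it is heavy, or single and not served. We write $Z,F,Y,X$ for the numbers of non-plain, faulty, heavy and extreme plaquettes.

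Given a stripe pattern $\omega$, a *cluster* is a connected set of sites that disagree with $\omega$, maximal when diagonal neighbors count as connected. Different clusters share no plaquette, so $U$ is additive over clusters.

Take $\omega$ to fill the even rows. Two kinds of cluster are *simple*. One is a vacancy. The other is a *split vacancy*, in which two even row sites of one column are empty and the site between them is occupied. A *free hop* replaces one simple cluster by another and changes nothing else. It either slides a vacancy along its row, or converts between a vacancy and a split vacancy. Two conversions can carry a vacancy to the next stripe.

We need four facts.

*i) In a rectangle with no faulty plaquette within distance 5, the configuration is one stripe pattern with vacancies. Vacancies in the same stripe are at least three sites apart.*

Each single plaquette is served by a slide into some site $x$, and all four plaquettes around $x$ are single. The other two can be served only by a slide into $x$ from the opposite side. Thus $x$ is the center of $11011$. Filling all such sites makes every plaquette plain.

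*ii) A cluster of diameter at most $g$, other than a vacancy, has a faulty plaquette within distance $g+10$.*

Otherwise *i)* applies to a rectangle around it. If the pattern there is $\omega$, the cluster is a vacancy. For any other pattern the cluster reaches the edge of the rectangle. This is clear for parallel stripes. For perpendicular stripes, every second site of an even row disagrees with $\omega$. Consecutive such sites are linked diagonally through either of two sites, which cannot both be vacant. All other disagreeing sites are adjacent to these chains.

*iii) Suppose the clusters near a bond have diameter at most $g$, and no faulty plaquette lies within distance $g+20$. Then a hop across the bond is free or creates an extreme plaquette.*

By *i)* and *ii)* only separated vacancies are present, so horizontal hops are free. A vertical hop avoids triply occupied plaquettes only if the boson moves toward a vacancy. It avoids empty plaquettes only if both row neighbors of the boson are occupied. The result is then a split vacancy.

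*iv) If the clusters near a bond are simple, every slide across it is free, and so is every hop that leaves them simple. The single plaquettes of a vacancy are served only by its own slides. Those of a split vacancy are not served.*

This follows by inspection. Among simple clusters, a boson in an odd row is the middle of a split vacancy and has no occupied near neighbor.

**A first energy bound**

The off diagonal elements of $H$ are nonpositive, so lower bounds need only be checked on normalized wave functions $\phi\ge0$. For these,

$$\langle H\rangle=\langle U\rangle-\sum_{\rm hops}2\phi\phi',$$

where $\phi,\phi'$ are the values on the two sides of a hop. We will often change a state by applying a map to configurations distributed as $\phi^2$. By the Schwarz inequality, hops that are carried into hops keep at least their total amplitude $\sum2\phi\phi'$.

Let $\Omega$ be the torus, or a region in which the configuration is frozen to stripe patterns near the boundary. For every integer $r\ge1$,

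$$H_\Omega\ge c\,(F+DY+V_1X+r^{-2}Z)-C|\Omega|\,(r^{-3}+D^{-1}).\tag{5}$$

To see this, write $-2\phi\phi'=(\phi-\phi')^2-\phi^2-\phi'^2$ for slides. The last two terms are paid for by the served plaquettes, since $\lambda>2$. Any other hop has a heavy side $\phi'$, and we use $2\phi\phi'\le cD\phi'^2+\phi^2/cD$. This gives Eq. 5 without the $Z$ term, and leaves over $\mathcal S=\sum_{\rm slides}(\phi-\phi')^2$.

Each served plaquette belongs to a vacancy in a row or column. Slide it in the positive direction until it has made $r$ steps, is blocked, or reaches a zero of $\phi$. At most $2|\Omega|/r$ vacancies can make $r$ steps, and a blocked vacancy has faulty plaquettes. Along each of the remaining sequences,

$$\phi_{\rm start}^2\le2\phi_{\rm end}^2+2r\sum(\phi-\phi')^2 .$$

Summing gives $\langle Z\rangle\le C|\Omega|/r+Cr^2(\mathcal S+\langle F\rangle)$, which completes Eq. 5. The bound remains true for $0\le t\le1$.

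**World lines**

Let $E_0\le0$ be the lowest energy over all particle numbers. Each sector that attains it has a unique ground state $\psi>0$. The observables in Eq. 3 conserve particle number, so it suffices to treat such a $\psi$.

Give an imaginary time history the weight $\exp[-\int(U-E_0)d\tau]$, a factor $t\,d\tau$ for each hop, and a factor $\psi$ at each end. This defines a stationary probability measure ${\bf P}$ whose equal time distribution is $\psi^2$.

During successive intervals of lengths $\tau_i$, we may restrict the configurations, forbid or reweight hops symmetrically, and add potentials. Let $H_i$ be the modified Hamiltonians and $\Phi$ the factor by which the weight of a history changes. Taking operator norms gives

$${\bf E}\,\Phi\le\prod_i\exp\big[-\tau_i\,\inf{\rm spec}(H_i-E_0)\big].\tag{6}$$

We call a random set *$p$-sparse* if it contains any $j$ given elements with probability at most $p^j$.

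## III. Diagonal Order

At fixed particle number, all configurations without heavy plaquettes have the same classical energy, whatever domain walls they contain. The walls are suppressed by the kinetic term $F$ of Eq. 5. To use this in a Peierls argument, we must control the energies of the doped regions on both sides of a wall.

Let $\Lambda$ be a nonempty proper union of $2\times2$ squares from a fixed tiling. Let $E(\Lambda,\omega)$ be the lowest energy when the configuration equals $\omega$ outside $\Lambda$. With $e=E_0/L^2$, let $\kappa$ be the least number such that

$$E(\Lambda,\omega)\le e|\Lambda|+\kappa|\partial\Lambda|\quad\text{for all }\Lambda,\omega.\tag{7}$$

In this section we vary $t$ from 0 to 1 with $U$ fixed. At fixed $L$ the number $\kappa$ is continuous in $t$ and vanishes at $t=0$. For a large even integer $w$, we show that $\kappa\le w^{-2}$ implies $\kappa\le w^{-2}/2$. Hence $\kappa\le w^{-2}$ at $t=1$, along with every consequence derived on the way.

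**Walls are rare**

Assume $\kappa\le w^{-2}$. Divide space into blocks of side $b=w^{10}$ and time into slices of length $w^{-8}$, and put $k=w^9$. A block is *closed* in a slice if at least $k$ hops touch it, or if it contains at least $k$ faulty plaquettes throughout.

Suppose that certain given blocks are closed in given slices. In each slice, let $\mathcal C$ consist of the closed blocks that can be reached from them through closed blocks, in steps of at most six blocks. If $|\mathcal C|>L/100b$, add a full row and a full column of blocks through one of its members, together with the closed blocks reachable from these. In either case at least $|\mathcal C|/201$ members of $\mathcal C$ are closed, and no other block within distance six is closed.

Around a block at distance two from $\mathcal C$, at most $Ck\ll b$ plaquettes are ever faulty or changed during the slice. We can therefore surround the block by a square ring of width 30 that avoids them, at a distance between $b/4$ and $b/2$. We choose the midline of the ring to follow the $2\times2$ tiling. Let $\Omega$ be the union of the squares bounded by these midlines and the blocks within distance one of $\mathcal C$.

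By *i)*, each connected part of $\partial\Omega$ lies in a frozen band carrying one pattern with vacancies. Filling the vacancies close to $\partial\Omega$ only lowers the energy. The restricted Hamiltonian then separates into $H_\Omega$ and one term $H_\Lambda$ for each component $\Lambda$ of the complement.

Either $\Lambda$ lies in a planar part of the torus, or all components of $\Omega$ have diameter less than $L/2$. In both cases each component of the complement of $\Lambda$ has a connected boundary, and so a single boundary pattern. Fill each such component with its minimizer from Eq. 7. The resulting state has energy at least $E_0$, so

$$H_\Lambda\ge e|\Lambda|-\kappa|\partial\Lambda| .$$

Sum over $\Lambda$, use $e\le0$, and apply Eq. 5 to $\Omega$ with $r=w^4$. The restricted Hamiltonian obeys

$$H-E_0\ge c\,(F+DY+w^{-8}Z)_\Omega-Cw^8|\mathcal C| .\tag{8}$$

The total amplitude of the hops touching $\mathcal C$ is at most $C\langle Z+DY\rangle_\Omega+C|\Omega|/D$. So Eq. 8 lets us multiply these hops by $\exp(c'w^{-8})$ and subtract a potential $c'F$, at a cost $e^{C|\mathcal C|}$ per slice in Eq. 6. Each closed block gains a factor $e^{c''w}$.

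There are at most $(Cb)^{C|\mathcal C|}$ choices for a set $\mathcal C$ of given size, its closed members and its rings. Summing over them shows that the closed blocks are $e^{-cw}$-sparse in space and time.

**The ordered state**

Call a block *tidy* if it and its eight neighbors contain at most $C_0k$ faulty plaquettes, for a large absolute $C_0$. Any two fault free rings around the same or neighboring tidy blocks cross, or are joined by a fault free strip. A tidy block thus has a pattern, which it shares with its tidy neighbors.

A block is tidy throughout a slice if no block within distance two is closed. The blocks that are ever untidy are therefore sparse too, with a parameter that is small for large $w$. We now fix $w$.

By Peierls counting, a connected untidy set of diameter at least $r$ contains or surrounds a given block with probability at most $Ce^{-cr}$. Where these sets are small, the tidy blocks that they do not surround form a connected *sea* with one pattern. Clusters relative to that pattern cannot cross the rings of the sea.

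Let $G_\omega$ be the event that all untidy components have diameter at most $\sqrt L$ and the sea has pattern $\omega$. These four events have total probability $1-O(e^{-c\sqrt L})$, and no hop connects two of them. On $G_\omega$, the diameter of the cluster at a given site has an exponential tail.

Restrict $\psi$ to the most probable $G_\omega$ and normalize. The energy rises by an amount that vanishes as $L\to\infty$. Averaging the squared wave function over even translations does not raise it further. Lattice symmetries give such a state for every pattern.

In this state, Eq. 5 with $r\approx D^{1/3}$ bounds $\langle Z\rangle/L^2$ and $\langle U\rangle/L^2$ by $CD^{-1/3}$. With the exponential tail, this shows that a cluster touches a given bond with probability $o(1)$ as $D\to\infty$.

Now erase every cluster not contained in $\Lambda$. No $u_p$ increases. A bond of $\Lambda$ at distance $d$ from $\partial\Lambda$ loses amplitude only when an erased cluster touches it. By the Schwarz inequality the loss is at most $C\min(o(1),e^{-cd})$. The terms that straddle $\partial\Lambda$ are $o(1)$ each. Hence Eq. 7 holds with $\kappa=o(1)$, uniformly in $t$. This closes the continuity argument.

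The same estimates apply to $\psi$ itself. On each $G_\omega$ the expected fraction of sites that disagree with $\omega$ is $o(1)$. *Therefore $S\ge1/4-o(1)$, which is the first part of Eq. 3.*

## IV. The Vacancy Gas

From now on $t=1$, and axes are chosen so that the most probable pattern $\omega$ fills the even rows. Put

$$N=\ln D,\qquad\ell=(D\varepsilon)^{-1/2},\qquad A=(\varepsilon\sqrt D)^{-1}.$$

We measure horizontal lengths in units of $\varepsilon^{-1/2}$, vertical lengths in units of $\ell$, and times in units of $1/\varepsilon$. A unit square contains $A$ sites, and $D^{1/16}\le\ell\le D^{1/8}$. We write $R(m)$ for a square of half side $m$ about a chosen center. Cluster diameters $g$ remain in lattice units, with $2\le g\le N^2$.

Let $h(\sigma)$ equal 1 for a vacancy and $\alpha$ for a split vacancy. By the choice of $\alpha$, one simple cluster moving by free hops has Hamiltonian $\mathcal D-\varepsilon$, where

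$$\mathcal D(f)=\sum_{\sigma\sim\sigma'}h(\sigma)h(\sigma')\Big(\frac{f(\sigma)}{h(\sigma)}-\frac{f(\sigma')}{h(\sigma')}\Big)^2 .\tag{9}$$

**Local energy bounds**

Define $Q=\varepsilon Z+F+\varepsilon D^2Y+D^3X$. Suppose the clusters near a region $R$ have diameter at most $g$. The hops in $R$ that are not free satisfy

$$\sum_{\rm slides}2\phi\phi'\le Cg^2\langle F\rangle,\qquad\sum_{\rm others}2\phi\phi'\le D^{-1/3}\big(\langle Q\rangle+\varepsilon|R|\big),\tag{10}$$

where the counts include a margin of $g+20$ sites.

Indeed, by *iii)* such a slide has a faulty plaquette nearby on both sides. For a hop with an extreme side $\phi'$ we use $2\phi\phi'\le D^{5/2}\phi'^2+D^{-5/2}\phi^2$. Any remaining hop has a heavy side $\phi'$, and a faulty plaquette nearby on its other side. There we use $2\phi\phi'\le D^{3/8}\phi'^2+D^{-3/8}\phi^2$.

If in addition the configuration equals $\omega$ outside $R(m)$, with $m\ge1$, then

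$$\langle H\rangle\ge c\langle Q\rangle-C\varepsilon Nm^2 .\tag{11}$$

To prove this, fix a configuration and let $f(\sigma)$ be the value of $\phi$ after the simple cluster $\sigma$ is added to it. Set $f(\sigma)=0$ if $\sigma$ would touch another cluster. Let $\mathcal K$ be the sum of $\mathcal D(f)$ over all configurations.

The simple clusters and their free hops contribute exactly $\mathcal K-\varepsilon\langle n_v+n_s\rangle$ to the energy, where $n_v,n_s$ count vacancies and split vacancies. The other clusters pay for their slides as in Eq. 5, and leave $c(F+DY+V_1X)$ counted on their own plaquettes. All remaining hops are covered by Eq. 10.

A blocked slide contributes $f^2$ to Eq. 9, so $\mathcal K$ controls the faulty plaquettes of vacancies. A split vacancy can always close, which gives

$$\langle n_s\rangle\le2\alpha^2\langle n_v\rangle+2\alpha\mathcal K .$$

By *ii)*, the clusters that are not simple contribute at most $Cg^4F$ to $Z$. It remains to bound $\varepsilon\langle n_v\rangle$.

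Tile $R(m)$ by squares of area $\xi/N$, with $\xi$ a small constant. On vacancy positions, Eq. 9 is a resistor network with horizontal conductance 1 and vertical conductance $\alpha/2$. The resistance between two points of a tile is at most $C\sqrt D\,N$. If the tile contains another vacancy then $f$ has a zero in it, so on that tile $\sum f^2\le C\xi\varepsilon^{-1}\mathcal D(f)$. Therefore

$$\varepsilon\langle n_v\rangle\le C\varepsilon Nm^2/\xi+C\xi\mathcal K,$$

and Eq. 11 follows. This step and the trial state below adapt standard dilute gas arguments [9].

Next take $J$ centers more than $N^7$ apart. Restrict to configurations in which the clusters meeting the squares $R(N^6)$ have diameter at most $g$. Let $q(m)$ be the sum of $\langle Q\rangle$ over the $J$ squares $R(m)$. We claim that, for fixed $m$,

$$q(m)\le C\langle H-E_0\rangle+C\varepsilon N(m^2+g^4)J .\tag{12}$$

We split each configuration at random into an inner and an outer one. Let $\vartheta$ rise linearly from 0 on $R(m+\frac13)$ to $\pi/2$ outside $R(m+\frac23)$. Each simple cluster is made inner with probability $\cos^2\vartheta$, independently. Any other cluster is inner if it meets $R(m+\frac12)$.

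The diagonal energy splits exactly, and hopping amplitude is lost only between $R(m+\frac14)$ and $R(m+\frac34)$. A free hop loses a fraction $1-\cos(\vartheta-\vartheta')$. This is $O(\varepsilon)$ horizontally and $O(D\varepsilon)$ vertically. In the vertical case we use $2D\varepsilon\phi\phi'\le\varepsilon\phi^2+\varepsilon D^2\phi'^2$, with $\phi'$ the split side. The other hops are bounded by Eq. 10.

The outer state has energy at least $E_0$, and Eq. 11 applies to the inner one. Thus

$$c\,q(m)\le\langle H-E_0\rangle+C\varepsilon Nm^2J+Cg^2\,[q(m+1)-q(m)] .$$

We now use hole filling [10]. Moving $Cg^2q(m)$ to the left gives a recursion in which $q(m+1)$ has coefficient $1-c/g^2$. Iterate it up to $N^6/2$, where $q\le D^CJ$ trivially. This yields Eq. 12.

A complementary bound keeps the gas from being too thin. Suppose the clusters meeting the squares $R(N^6)$ are all simple, and let $n$ count those in the squares $R(K)$. For a large constant $K$,

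$$C\langle H-E_0\rangle+\varepsilon\langle n\rangle\ge\varepsilon NJ .\tag{13}$$

For the proof, split as before with $\vartheta$ rising from $R(K/2)$ to $R(K)$. The loss is at most $CK^{-2}q(K+1)\le C\langle H-E_0\rangle+C\varepsilon NJ$. The inner energy is at least $-\varepsilon\langle n\rangle$.

Into each emptied square of the outer state, insert $j\approx cK^2N$ simple clusters. Their wave function is a product of factors $h$, smooth envelopes supported in $R(K/4)$, and pair factors. Each pair factor rises logarithmically from 0 at distance $\ell^{-3/4}$ to 1 at distance $\ell^{-1/2}$, so its squared gradient has integral $O(1/N)$. Changes of normalization and three body terms are smaller by powers of $\ell$. The added energy is at most

$$\varepsilon\,\big[Cj/K^2+Cj^2/(K^2N)-j\big]\le-\varepsilon j/2 .$$

The outer state therefore has energy at least $E_0+c\varepsilon K^2NJ$. Taking $K$ large proves Eq. 13.

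**Typical histories**

Divide space and time into *cubes* of side $N^7$. Consider events attached to $J$ cubes that are pairwise at least 20 cubes apart. We call such events *negligible* if, for each fixed $a$ and large $D$, their joint probability is at most $N^{-aJ}$ for all $J$. In the estimates below, the location of the event can be chosen separately in each cube. A union over $N^C$ locations per cube is thus still negligible.

We require the following properties within five cubes of a given cube. Each uses its predecessors only within a margin of $N^6$.

*a) There is a sea at all times, and its clusters have diameter at most $N^2$.*

By Section III, failure in $J$ cubes has probability at most $(D^Ce^{-cN^2})^J$. A single hop cannot change the pattern of the sea. The remaining properties are required only when this pattern is $\omega$, and they too fail only on negligible events.

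*b) All clusters are simple.*

Apply Eqs. 6, 10 and 12 with $g=N^2$, over a time $N^{-9}$. In $R(1)$, multiply the hops that are neither free nor slides by $D^{1/4}$. Multiply the slides that are not free by $\exp(c/g^2)$, and subtract a potential $cF/g^2$. The cost is $e^C$ per center.

Suppose a cluster that is not simple meets $R(1/4)$ during the interval. By *iv)*, slides cannot create it from simple clusters or turn it into them. So either a hop of the first kind occurs, or $F\ge1$ throughout, or the cluster leaves $R(3/4)$ by at least $c\ell/g$ slides. Each alternative gains a factor of at least $D^{1/4}$.

By *iv)*, the history now consists of *lines*. These are trajectories of simple clusters that move by free hops and never touch.

*c) Averaged over a unit time, a unit square contains at most $CN$ lines. Averaged over a fixed time $s\le1$, the square $R(K)$ contains at least $c_1N$ lines, where $c_1$ does not depend on $s$.*

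Use Eq. 6 with Eq. 12 for $g=2$, and with Eq. 13. The failure probability is at most $e^{-csN}$ per center.

*d) No line travels a distance $N^2$ within a time 6.*

This needs the kernel $p_\tau$ of Eq. 9. In lattice momenta, $\mathcal D$ is the matrix

$$\begin{pmatrix}2-2\cos k_x+2\alpha&-2\cos k_y\\-2\cos k_y&2/\alpha\end{pmatrix}.$$

Its upper eigenvalue is at least $2/\alpha$. Its lower one is $(2-2\cos k_x+2\alpha\sin^2k_y)(1+O(\alpha))$, with an eigenvector whose split component is $O(\alpha)$. Fourier inversion gives the local central limit theorem, with generator $\partial_x^2+2\partial_y^2$, for $1/\ell\le\tau\le6$. On that range a shift of contour gives

$$p_\tau(\sigma,\sigma')\le\frac{Ch(\sigma)h(\sigma')}{A\tau}\,e^{-|\sigma-\sigma'|/\sqrt\tau}.\tag{14}$$

It also gives $p_\tau\le Ce^{-|\sigma-\sigma'|}$ for all $\tau\le6$. By a *walk* we mean the Markov process with jump rates $h(\sigma')/h(\sigma)$. It is reversible with respect to $h^2$, and its bridges converge to Brownian bridges.

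If a segment of a line is removed, the weight of the history factors into the free weight of the segment and the weight of the remainder. The remainder is a history in which one cluster is annihilated and one is created. Dropping the condition that it avoid the segment gives an upper bound. Its total weight is then at most 1, since these operators and the evolution under $H-E_0$ all have norm at most 1. Summing over the ends of a segment with displacement $N^2$ gives $D^Ce^{-N^2}$ per cube. This proves *d)*.

We can now find the doping, $\delta=\sum_p\langle2-n_p\rangle/4L^2$. Each line contributes one to $\sum_p(2-n_p)/4$. By *c)*, the time average of this sum over $R(K)$ is typically between $cN$ and $CN$.

On histories satisfying *a)*, Eqs. 6 and 12 bound the second moment of that average by $CN^{18}$, so negligible events contribute $o(1)$. Failure of *a)* contributes $O(e^{-cN^2})$. The same reasoning applies to all four patterns, and ${\bf P}$ is translation invariant. *Hence $cN/A\le\delta\le CN/A$, which is the second part of Eq. 3.*

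**Comparison with independent walks**

Let $P$ be the measure on walks over the time interval $[0,1]$ with initial weight $h^2$. Define

$$\nu(d\gamma)=CNA^{-1}e^{|\gamma(0)|+|\gamma(1)|}P(d\gamma).$$

Let $f\ge0$ be supported on paths that visit $R(4K)$. Restricting to histories that obey *a)* to *d)*, we have

$${\bf E}\sum_{\text{distinct lines}}f(\gamma_1,\dots,\gamma_j)\le\int f\,d\nu^j .\tag{15}$$

For a product of such sums in separated cubes, the bounds multiply.

To derive Eq. 15, note that by *c)* the weighted count $\sum_\sigma e^{-|\sigma|}$ in $R(N^3)$ is at most $CN$ during half of each of the intervals $[-2,-1]$ and $[2,3]$. Average over one such time from each interval, and remove the $j$ lines between these times, as *d)* permits. Bound their portions outside $[0,1]$ by Eq. 14.

Each end of a removed line then acts by $\sum_\sigma h(\sigma)e^{-|\sigma|}b_\sigma$ or its adjoint, where $b_\sigma$ annihilates the cluster $\sigma$. On states with weighted count at most $CN$, the Schwarz inequality bounds the norm of this operator by $C\sqrt{NA}$. Multiplying the norms gives Eq. 15.

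Now take moments of order $j=\lfloor N^{1/3}\rfloor$ and sum over coincidences among the lines.

- If $0\le f\le C'$, the moment of $\sum f(\gamma)$ is at most $(\int f\,d\nu+C'j)^j$.
- If $0\le f(\gamma,\gamma')\le1$ and its integral over either variable is at most $C'$, the moment of the pair sum is at most $(\int f\,d\nu^2+4C'j+4j^2)^j$.

So outside negligible events

$$\sum_\gamma f\le2\int f\,d\nu+N^{1/2},\qquad\sum_{\gamma\ne\gamma'}f\le2\int f\,d\nu^2+N^{3/4}.\tag{16}$$

Two paths *meet* if at some time they are within $\ell^{-1/2}$ of each other. After meeting, two walks spend an expected time at least $cN/\ell$ this close during the next interval of length $1/N$. If they start $N^{-2}$ apart, their unconditional expected time this close is at most $C\ln N/\ell$. They therefore meet with probability $O(\ln N/N)$.

The same bound holds for bridges of fixed duration whose endpoints at equal times are $N^{-2}$ apart. This is because each half of a bridge has bounded density relative to a walk.

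Given a path $\gamma$ on a time interval of length $s$ and an independent walk, let $B$ be the area of the set of translations that make the walk meet $\gamma$. If $\gamma$ is itself a walk and $s\ge1/N$, the occupation time argument gives $EB\le Cs/N$. Ordering the meeting times and using the Markov property gives $EB^j\le j!(Cs/N)^j$.

For fixed $s$, divide the interval into $\sqrt N$ parts. Subadditivity and an exponential Markov bound show that $B\le Cs/N$ except with probability $e^{-c\sqrt N}$. Call $\gamma$ *tame* if the root mean square of $B$ over the other walk is at most $Cs/N$. Walks and bridges are tame except with probability $e^{-c\sqrt N}$. By Eq. 15, so are all lines outside a negligible event. For a tame path in $R(3K)$, the Schwarz inequality shows that the paths meeting it have $\nu$-measure at most $Cs$.

Finally, let $\mathcal G$ be a set of paths. Attach to each $\gamma\in\mathcal G$ a random tame *test path* in $R(3K)$, defined on a fixed interval of length $s$. Assume that its law, integrated over $\mathcal G$ against $\nu$, has bounded density relative to $\nu$.

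The *exposure* of a line is the expected number of other lines that its test path meets, or that are within $N^{-2}$ of the test path at its endpoints. Equation 16 applies, and outside a negligible event

$$\sum_{\gamma\in\mathcal G}\text{exposure}(\gamma)\le Cs\,\nu(\mathcal G)+N^{3/4}.\tag{17}$$

The constant $C$ depends neither on $s$ nor on the density bound.

## V. Off Diagonal Order

We compute $\langle a_xa_y^\dagger\rangle$ by cutting lines and reconnecting them along a route between the two points. A fixed route would lose a factor at every step, so we average over routes. This idea comes from work on unpredictable paths [11,12], and Ref. [8] applies it to bosonic trajectories. The routes of Ref. [8] run through three space dimensions. Ours must also travel in imaginary time, so we first reduce the problem to integer currents on a space-time network.

**A network of world lines**

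Let $\theta$ be small and $\varrho$ large. Place the vertex $(i,j,l)$ of a box in $\mathbb Z^3$ at position $\varrho\sqrt\theta\,(i,j)$. Its time is $l\theta$ if $i+j+l$ is even and $(l+2)\theta$ otherwise. The box covers half the torus in each space direction, and a sufficiently long time.

Every edge runs forward in time from an even to an odd vertex, and lasts $\theta$, $2\theta$ or $3\theta$. Draw it as two segments with a corner at its middle time. A generic periodic displacement of the corners makes the edges disjoint except at common vertices.

Thicken the edges into tubes of radius $c\varrho\sqrt\theta$. For small $c$, the tubes of two half edges are separated unless they share a vertex or a corner. Put a small spatial *window* around each vertex and corner.

A *piece* on an edge $e$ is a portion of a line that lasts as long as $e$, stays in its tube, and passes through its three windows as an unsplit vacancy. Distinct pieces never overlap. Let $m_e$ be their number, and let $\beta_eA$ be the $P$-measure of the paths that form a piece. Then $\beta_e$ stays positive as $D\to\infty$, and these paths have $\nu$-measure at most $C\beta_eN$.

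We first show that, outside a negligible event,

$$m_e\ge c_2\beta_eN,\tag{18}$$

with $c_2$ independent of the geometry once $\theta$ is small.

Center an interval of length $s$ on the edge. A *candidate* is a line that visits $R(K)$ and stays in $R(2K)$ during this interval. By *c)* and Eq. 16, there are at least $3c_1N/4$ candidates if $s$ is small.

As test path for a candidate, take a bridge with the same endpoints, conditioned to be tame, stay in $R(3K)$ and form a piece on $e$. By the local limit theorem, this condition has probability at least $c_s\beta_e$, with $c_s$ independent of $\theta$. Using Eq. 17, fix $s$ so small that at least $c_1N/2$ candidates have exposure at most $1/4$.

Choose an ordered list of $j=\lfloor N^{1/3}\rfloor$ of these candidates, and replace them by their test paths. Each test path avoids the other lines with probability at least $3/4$. Given that they all do, they meet one another with probability $O(j^2\ln N/N)=o(1)$. For fixed endpoints and fixed other lines, the replacements thus carry at least $\frac12(3c_s\beta_e/4)^j$ times the total weight of the originals.

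If Eq. 18 failed originally, the new history has at most $c_2\beta_eN+j$ pieces on $e$. The list can then be recovered in at most $(c_2\beta_eN+j)^j$ ways. So the probability of failure is at most

$$2\left[\frac{c_2\beta_eN+j}{(c_1N/2-j)\,3c_s\beta_e/4}\right]^j\le2^{-j}$$

for small $c_2$. Replacements in separated cubes can be made simultaneously. This proves Eq. 18.

Call a vacancy position in a window *clear* if a walk started there touches a cluster of the history with probability at most $\zeta$. At a vertex the walk runs for a time $3\theta/4$, in the time direction of the edges. At a corner it runs in each direction for a quarter of the edge's duration.

Apply Eq. 17 with these walks as test paths, conditioned to be tame and to stay in $R(2)$. The conditioning removes probability less than $\zeta/2$ when $\theta$ is small. With Eq. 18, we find that all but a fraction $C\theta/c_2\zeta$ of the pieces are *sound*. This means that their three window positions are clear once the piece itself is removed, and are at least $N^{-2}$ from all other lines.

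We also apply Eq. 16 to $N$ times the probability that a tame line meets such a walk from a uniformly chosen position in a window. For small $\theta$, it shows that at least half of each window is clear.

Call a cube *regular* if *a)* holds and, when the sea has pattern $\omega$, all the later properties hold within two cubes of it. Irregularity is negligible.

**Reduction to integer currents**

Fix a large integer $M$. For each edge, draw $k'_e$ and $k''_e$ independently and uniformly from $\{0,\dots,M\}$, and put $k_e=k_e'+k_e''$. Choose uniformly an ordered list of $k_e$ pieces on $e$ and erase them. If there are too few pieces, erase none. Let $m_e^\circ$ be the number left. We record the erased history, including the $r_v$ loose ends at each vertex $v$. Clearness now refers to this history.

Given the record and the midpoints of the erased pieces, the weight factors. An edge contributes $[(m_e^\circ+1)\cdots(m_e^\circ+k_e)]^{-1}$. A vertex contributes the total weight $W_v$ of all ways to join its ends to the adjacent midpoints, within the tubes and without contact.

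Let $p_{ve}$ be the largest free weight for propagation between the windows of $v$ and $e$. Suppose the ends and midpoints at $v$ are clear, and pairwise $N^{-2}$ apart within each window. Then

$$\Big(1-\frac1M\Big)\,r_v!\prod_{e\ni v}p_{ve}^{k_e}\;\le\; W_v\;\le\; r_v!\prod_{e\ni v}p_{ve}^{k_e}.\tag{19}$$

The upper bound drops all constraints. For the lower bound there are at most $12M$ bridges to consider. Take $\varrho$ so large that they rarely leave their tubes. Next take the windows so small that the free weights are nearly constant. Then take $\zeta$ so small that the bridges rarely touch the erased history. They meet one another with probability $o(1)$. By Brownian scaling these choices do not depend on $\theta$, which we choose afterward.

We remove the error in Eq. 19 by tossing coins. A vertex is *active* if all of the following hold:

- its ends and adjacent midpoints are clear and separated;
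- its own window and the adjacent ones are at least half clear;
- $m_e^\circ\ge\sqrt N$ on its edges;
- a coin succeeds, with probability equal to the left side of Eq. 19 divided by $W_v$.

On an edge between active vertices, let $g_e$ be the number of clear positions. The number of separated lists of midpoints, times the edge factor, is $(1-o(1))(g_e/m_e^\circ)^{k_e}$. A second coin reduces this to exactly $(1-1/M)(g_e/m_e^\circ)^{k_e}$. If it succeeds, the edge is *live*. Every coin succeeds with probability at least $1-1/M$.

Add to the record the active vertices, the live edges, and all variables on the other edges. Given the record, the $k_e',k_e''$ on live edges have weight exactly $\prod_ex_e^{k_e'+k_e''}$, for some numbers $x_e>0$. The only constraint is that $\sum_{e\ni v}k_e$, summed over live edges, equal a recorded number $\bar d_v$.

Let $z(d)$ be the sum of $\prod_ex_e^{k'_e}$ over all $k'$ with $\sum_{e\ni v}k_e'=d_v$. Take even vertices $u,u'$ at the same time, put $\chi=1_u-1_{u'}$, and define

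$$\Xi_0=\sum_dz(d)z(\bar d-d),\qquad\Xi_\pm=\sum_dz(d)z(\bar d\pm\chi-d).$$

Let $G(u,u')$ be the sum of $\langle a_xa_y^\dagger\rangle$ over $x$ in the window of $u$ and $y$ in that of $u'$. It is the total weight of histories in which a vacancy appears at $x$ and one disappears at $y$. Apply the same erasures and coins to these histories.

Among their records are those obtained from an ordinary record, with $u$ and $u'$ active, by adding an end $x$ and deleting an end $y$. Different choices give different records. There are at least $cA$ choices of $x$ that are clear and separated from the other ends. The $r_{u'}$ choices of $y$ make up for the change in $r_{u'}!$, while $r_u!$ only increases. Hence

$$G(u,u')\ge cA\,{\bf E}\,[\Xi_+/\Xi_0;\ u,u'\text{ active}] .$$

Since $G$ is symmetric, the same bound holds with $\Xi_-$, and so with $\sqrt{\Xi_+\Xi_-}$. Write $\Xi_+=\sum_dz(d+\chi)z(\bar d-d)$ and apply the Schwarz inequality. This gives

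$$G(u,u')\ge cA\,{\bf E}\sum_d\sqrt{\pi(d)\,\pi(d+\chi)},\tag{20}$$

where $\pi(d)=z(d)z(\bar d-d)/\Xi_0$ is the conditional law of the vertex sums of $k'$. The sum vanishes unless $u$ and $u'$ are active.

By concavity, Eq. 20 remains true if we also condition on every $k_e$. *The unknown weights $x_e$ then drop out, and the $k_e'$ become independent and uniform on intervals.*

Call an edge *good* if it is live and $\sqrt M\le k_e\le2M-\sqrt M$. Let $\Gamma$ be a self avoiding route of good edges from $u$ to $u'$. Alternately raising and lowering $k_e'$ along $\Gamma$ changes $d$ by $\chi$. This move is allowed if one end value of each interval is avoided.

Condition the uniform law on that event, and average over a random choice of $\Gamma$. By independence of the edges, the density of the averaged law has second moment at most

$$I=E\,\exp\big(M^{-1/2}|\Gamma\cap\Gamma'|\big).$$

Here $\Gamma'$ is an independent copy, and we count common vertices. The same bound holds after the move. If $\pi_1$ is the resulting law of $d$ before the move, then $\sum\pi_1(d)^2/\pi(d)\le I$ and $\sum\pi_1(d)^2/\pi(d+\chi)\le I$. Hölder's inequality applied to $\sum\pi_1=1$ gives

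$$\sum_d\sqrt{\pi(d)\,\pi(d+\chi)}\ge1/I .\tag{21}$$

This holds for any law of good routes, however it is selected.

**Choice of routes**

We use the following statement. Its construction follows Refs. [11], with detours as in Ref. [8].

*Let two points of $\mathbb Z^3$ be a large distance $n$ apart. Suppose a set of blocked vertices is $p$-sparse within $n^{0.95}$ of the segment joining them, with $p$ small. With probability at least $1-C\sqrt p$, there is a law of unblocked self avoiding routes between them, in that neighborhood, such that*

$$E\,e^{c_0|\Gamma\cap\Gamma'|}\le C/\sqrt p .\tag{22}$$

*Here $c_0$ and $C$ are absolute.*

Parametrize the segment by its longest coordinate, $m=0,\dots,n$. For each $j$ with $2^j\le n/8$, place equally spaced nodes between $2^j$ and $2^{j+1}$ apart. Give the interior nodes independent transverse displacements, uniform in a centered square of side $2^{0.9j}$. Give the end nodes none. Interpolate linearly and sum over $j$. The resulting displacement $y_m$ has bounded increments, and rounding gives a lattice route $\Gamma_0$.

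For $m<m'\le n/2+1$, condition on all variables that affect the route up to $m$. Some unused node, at a scale comparable to $m'-m$, enters $y_{m'}$ with weight at least $1/2$, unless $m'-m$ is bounded. For two independent routes, the conditional mean of $e^{-c|y_{m'}-y'_{m'}|}$ is thus at most $C(m'-m)^{-1.8}$. This is summable.

The second half of the route is treated by reversal. Expanding moments in order of $m$, we find that

$$T=\sum_{x\in\Gamma_0,\;x'\in\Gamma_0'}e^{-|x-x'|}$$

has $j$th moment at most $j!\,C^j$. Hence $Ee^{cT}\le C$.

To avoid blocked vertices we use Kesten's theorem [13]. For a finite subset of $\mathbb Z^3$ that is connected with diagonal steps allowed, the vertices at distance one that are accessible from infinity form a nearest neighbor connected set. With probability $1-Cp$, no blocked component contains or surrounds an endpoint, and none has diameter above $\sqrt n$. We can then reroute $\Gamma_0$ along these boundaries and erase loops.

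Group the blocked vertices into components using steps of length two. The overlap $|\Gamma\cap\Gamma'|$ is at most $T$, plus 27 times the total size of the components within distance one of both original routes. Sum over disjoint families of such components, using sparseness and the exponential bound on the number of connected sets. The average of $e^{c_0|\Gamma\cap\Gamma'|}$ is at most $E\,e^{(c_0+C\sqrt p)T}\le C$. Markov's inequality gives Eq. 22.

We apply this statement on two scales. On the smaller one, fix a history and a regular cube with pattern $\omega$. Block a network vertex if any of its edges is not good. It is unblocked provided that the nearby $k_e$ are in the required range, the nearby erased pieces are sound, and the nearby coins succeed. These conditions involve independent choices within a bounded distance. The blocked set is therefore $p$-sparse once $M$ is large and $\theta$ is small.

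Choose an even vertex at the center of each cube, at equal times for cubes in the same time layer. With probability $1-C\sqrt p$, Eq. 22 provides a random *link* from the center of our cube to each of the six neighboring centers.

On the larger scale, block a cube if it is irregular, or if it has pattern $\omega$ and lacks a link. Given the history, links in distant cubes are independent. The blocked cubes are thus sparse, with a parameter that is small when $p$ is small and $D$ is large. Fix $p$ accordingly.

With probability at least $9/10$, two distant cubes are then joined by random routes $\Pi$ of unblocked cubes with $Ee^{c_0|\Pi\cap\Pi'|}\le C$. The first cube has pattern $\omega$ with probability at least $1/5$, by Section III. Neighboring regular cubes share their pattern. So with probability at least $1/10$, every cube on these routes has its links.

Sample the links along $\Pi$ independently, join them, and erase loops to obtain $\Gamma$. Two links can intersect only if they share an endpoint. There are at most $4|\Pi\cap\Pi'|$ such pairs, and they can be split into four families of independent pairs.

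The kernel $e^{c_0|\Gamma\cap\Gamma'|}$ is positive definite, so Eq. 22 also bounds the overlap of two different links. The Hölder and Jensen inequalities give

$$I\le E\,(C/\sqrt p)^{4|\Pi\cap\Pi'|/(c_0\sqrt M)}\le E\,e^{c_0|\Pi\cap\Pi'|}\le C$$

when $M$ is large. The constants have been chosen in the order $w$, $K$, $s$, $p$, $M$, $\varrho$, window size, $\zeta$, $\theta$.

Equations 20 and 21 now give $G(u,u')\ge cA$ for distant cube centers at equal times in the middle of the network. There are at least $c(L^2/AN^{14})^2$ such pairs. All terms $\langle a_x^\dagger a_y\rangle$ are nonnegative, so

$$n_0\ge\frac{c}{AN^{28}} .$$

*Since $\delta\le CN/A$, this proves the last part of Eq. 3.*

## VI. Related issues

In simulations at fixed density, both order parameters can be nonzero merely because the system has phase separated [4]. That does not happen here. With probability tending to one, a single striped sea spans the lattice, and its holes have exponentially decaying sizes.

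The two orders also do not belong to different terms of a superposition. The operator $a_x^\dagger a_y$ changes two sites and cannot connect different events $G_\omega$. Thus $n_0$ is asymptotically the weighted average of its values in the states $\psi1_{G_\omega}$. At least one of these symmetry broken states has both stripes and a condensate.

The couplings in Eq. 2 are much larger than those used in simulations, and the power of $\ln D$ in Eq. 3 is not expected to be sharp. We have proved off diagonal long range order, but have not estimated the winding number stiffness measured in Refs. [3–5]. Moderate couplings, positive temperatures and the transition to the uniform superfluid are also outside this analysis.

## VII. Conclusions

We have proved that the hard core Bose–Hubbard Hamiltonian on the square lattice has a striped supersolid phase, in an open set of finite repulsive couplings and chemical potentials. The kinetic energy of the vacancies suppresses domain walls and keeps the stripes ordered. Tunneling between stripes lets the same vacancies condense. The phase that Ref. [3] identified numerically therefore exists in the thermodynamic limit.

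## References

[1] O. Penrose and L. Onsager, Phys. Rev. **104**, 576 (1956); A. F. Andreev and I. M. Lifshitz, Sov. Phys. JETP **29**, 1107 (1969).

[2] H. Matsuda and T. Tsuneto, Suppl. Prog. Theor. Phys. **46**, 411 (1970); K. S. Liu and M. E. Fisher, J. Low Temp. Phys. **10**, 655 (1973); C. Bruder, R. Fazio and G. Schön, Phys. Rev. B **47**, 342 (1993).

[3] R. T. Scalettar, G. G. Batrouni, A. P. Kampf and G. T. Zimanyi, Phys. Rev. B **51**, 8467 (1995); G. G. Batrouni *et al.*, Phys. Rev. Lett. **74**, 2527 (1995).

[4] G. G. Batrouni and R. T. Scalettar, Phys. Rev. Lett. **84**, 1599 (2000).

[5] F. Hébert *et al.*, arXiv:cond-mat/0105450; K.-K. Ng and Y.-C. Chen, arXiv:0710.3463; L. Dang, M. Boninsegni and L. Pollet, arXiv:0803.1116.

[6] T. Kennedy, E. H. Lieb and B. S. Shastry, Phys. Rev. Lett. **61**, 2582 (1988); M. Aizenman, E. H. Lieb, R. Seiringer, J. P. Solovej and J. Yngvason, Phys. Rev. A **70**, 023612 (2004).

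[7] C. Borgs, R. Kotecký and D. Ueltschi, Commun. Math. Phys. **181**, 409 (1996); N. Datta, R. Fernández and J. Fröhlich, J. Stat. Phys. **84**, 455 (1996).

[8] OpenAI, *Ground-state condensation in the dilute hard-sphere gas*, preprint, github.com/openai/math (September 2026).

[9] F. J. Dyson, Phys. Rev. **106**, 20 (1957); E. H. Lieb and J. Yngvason, J. Stat. Phys. **103**, 509 (2001).

[10] K.-O. Widman, Manuscripta Math. **5**, 299 (1971).

[11] I. Benjamini, R. Pemantle and Y. Peres, Ann. Probab. **26**, 1198 (1998); O. Häggström and E. Mossel, Ann. Probab. **26**, 1212 (1998).

[12] E. Abbe, L. Massoulié, A. Montanari, A. Sly and N. Srivastava, Math. Stat. Learn. **1**, 227 (2018); C. Garban and T. Spencer, J. Math. Phys. **63**, 093302 (2022).

[13] H. Kesten, Lecture Notes in Math. **1180**, 125 (1986); Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013), Theorem 4 of arXiv:0711.1713.
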